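# Strong Asymptotics of the Step Problem for the KdV Hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary real linear combination of the KdV flows with step initial data. We prove that along every ray the solution approaches an explicit modulated finite-gap wave at an algebraic rate. For the higher order KdV equations, this shows that the self-similar Whitham solution of Pierce and Tian describes the individual oscillations, uniformly across the trailing edge.

## 1. Introduction

For small $\epsilon$, solutions of the KdV equation
$$u_t+6uu_x+\epsilon^2u_{xxx}=0$$
develop oscillations of wavelength $O(\epsilon)$. Their averages are determined by the minimization problem of Lax and Levermore [11], and their envelope obeys the Whitham equations. Neither description locates the individual oscillations.

The same questions arise for every flow of the KdV hierarchy,
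$$\epsilon L_t=[L,\ p(L^{1/2})_+],\qquad L=\epsilon^2\partial_x^2+u. \tag{1.1}$$
Here $p$ is a real odd polynomial of degree $2m+1\ge3$, and $+$ denotes the differential part. The choice $p(\kappa)=4^m\kappa^{2m+1}$ gives the $m$-th KdV equation. We study (1.1) with the data
$$u(x,0)=1\quad(x<0),\qquad u(x,0)=0\quad(x>0). \tag{1.2}$$

Since $p$ is arbitrary, this includes every step, with left value $a$ and right value $b\neq a$. If $a>b$, shifting and rescaling $u$ and $x$ gives (1.2) and replaces $p$ by the polynomial part of $p(\sqrt{b+(a-b)\kappa^2})$. If $a<b$, we first reflect $x$, which changes the sign of $p$. The data are scale invariant, so the small dispersion limit is the long-time limit of the equation with $\epsilon=1$.

For KdV, the Whitham solution was found by Gurevich and Pitaevskii [8], and the solitons at its leading edge by Khruslov [9]. The elliptic asymptotics were derived in [5]. Egorova, Piorkowski and Teschl [6] proved them with error $O(t^{-1})$, for smooth steplike data and away from both edges.

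For $m\ge2$ the Whitham equations are not strictly hyperbolic. Pierce and Tian solved them for all steps when $m=2$ [13], and for the step (1.2) for every $m$ [14]. They also constructed the Lax–Levermore minimizer, but did not estimate the solution of (1.1) itself. Claeys and Grava [2] obtained asymptotics for the hierarchy with analytic decaying data, up to the first breaking. Global flows for sufficiently smooth non-decaying data are constructed in [10]. We know of no earlier asymptotic theorem for (1.1)–(1.2) with $m\geq2$.

We prove that (1.1)–(1.2) has an inverse scattering solution which is smooth for $t>0$, and that
$$u=\text{a modulated finite-gap wave with explicit phases}+O\big((\epsilon/t)^\delta\big),\qquad \delta=\delta(m)>0 .$$
This holds for every $p$ and on every ray. For bounded $x/t$, the estimate loses uniformity only where a spectral band shrinks to a point. In the case of [14], it is therefore uniform across the trailing edge and the junction of the two Whitham regions. Only a shrinking sector behind the leading edge is left out. The exponent $\delta$ is small, and we make no attempt to optimize it.

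A steepest descent proof would need a separate local model at each transition. We use instead the positivity of the Marchenko operator, and trap the Jost solution between two explicit trial functions. This is the hypercircle idea of Prager and Synge [15]. Related extremal and duality arguments appear in Widom [18] and in Peherstorfer, Volberg and Yuditskii [12]. We also borrow the $g$-function of [4] and the discretization of equilibrium measures used for varying weights [17].

Section 2 constructs the solution. Section 3 treats the minimization problem and defines the modulated wave. Section 4 proves the asymptotic formula, and Section 5 applies it to the self-similar solution of [14].

## 2. The Initial Value Problem

We set $\epsilon=1$ until Section 5. Write
$$\lambda=\kappa^2\quad(\operatorname{Re}\kappa>0),\qquad \kappa_1=\sqrt{\lambda-1}\sim\kappa,\qquad \theta=x\kappa-tp(\kappa).$$
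Functions of $\kappa$ are also regarded as functions of $\lambda$. Values on the real $\lambda$-axis are limits from above, so $\lambda<0$ means $\kappa=ik$ with $k>0$.

The reflection coefficient of the step is $r=(\kappa-\kappa_1)/(\kappa+\kappa_1)$. It satisfies
$$r=-\rho,\quad \rho=(\sqrt{1+k^2}-k)^2\qquad(\lambda<0),$$
$$|r|=1,\quad \operatorname{Im}r=-w,\quad w=2\kappa\sqrt{1-\kappa^2}\qquad(0<\lambda<1).$$
Thus $1-\rho\asymp\min(1,k)$ and $\rho\asymp(1+k)^{-2}$. Also $1-r^2=4\kappa\kappa_1/(\kappa+\kappa_1)^2$, which has modulus $2w$ on $(0,1)$.

Let $H$ be the real Hilbert space of $H^2$ functions in $\operatorname{Re}\kappa>0$ that are real for $\kappa>0$, with $\|f\|_H^2=\frac1{2\pi}\int_{\mathbb R}|f(ik)|^2dk$. Let $H_0$ be the dense subspace of those $f$ with $\kappa^jf\in H$ for all $j$. Put
$$\Lambda(y)=\frac1{2\pi}\int_{\mathbb R}r\,y(ik)\,dk+\frac1\pi\int_0^1y\,w\,d\kappa .$$
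For functions on $\lambda<1$ that are real on $(0,1)$, define
$$\langle y_1,y_2\rangle=\frac1\pi\operatorname{Re}\int_0^\infty(\bar y_1+ry_1)y_2\,dk+\frac1\pi\int_0^1y_1y_2\,w\,d\kappa .$$
This form is positive:
$$\|y\|^2=\frac1\pi\int_0^\infty\big[(1-\rho)(\operatorname{Re}y)^2+(1+\rho)(\operatorname{Im}y)^2\big]dk+\frac1\pi\int_0^1y^2w\,d\kappa. \tag{2.1}$$

For $f\in H$ we have $\|e^{-\theta}f\|^2=\|f\|_H^2+\Lambda(e^{-2\theta}f^2)$. The last term is a compact form. Its first part is a Hankel form with a continuous symbol vanishing at infinity, and its second is trace class because $\int_0^1w\,d\kappa/\kappa<\infty$. By positivity, $\|e^{-\theta}f\|$ is an equivalent norm on $H$ for fixed $x,t$. Hence
$$V(x,t)=\min_{f\in H}\Big\{\|f\|_H^2+\Lambda\big(e^{-2\theta}(1+f)^2\big)\Big\}$$
is attained at a unique $f$. We set $\psi=e^{-\theta}(1+f)$.

The Euler–Lagrange equation is the Marchenko equation (compare [7]),
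$$f(\kappa)=-\Lambda_s\Big(\frac{e^{-\theta(s)}\psi(s)}{\kappa+s}\Big). \tag{2.2}$$
In particular $V=-\lim_{\kappa\to+\infty}\kappa f$. Since $\int h(ik)dk=0$ for $h\in H_0$, the equation can also be written as
$$\langle\psi,e^{-\theta}h\rangle=0\qquad(h\in H_0). \tag{2.3}$$

**Lemma 2.1.** *Let $F$ be analytic in $\operatorname{Im}\lambda>0$ and real for $\lambda>1$, with $Fe^{-\theta}$ bounded. Define*
$$B[F]=\frac{\bar F-rF}{1-r^2}\quad(\lambda<0),\qquad B[F]=-\frac{\operatorname{Im}F}{w}\quad(0<\lambda<1).$$
*Then $B[F]$ satisfies (2.3), and every $A\in e^{-\theta}(1+H)$ satisfies*
$$\|\psi-A\|\le\|A-B[F]\| .$$

*Proof.* Write $B=B[F]$. For $\lambda<0$ we have $\bar B+rB=F$. Cauchy's theorem in the first quadrant of the $\kappa$-plane gives
$$\operatorname{Re}\int_0^\infty Fe^{-\theta}h\,dk=\int_0^1(\operatorname{Im}F)\,e^{-\theta}h\,d\kappa,$$
which is (2.3) for $B$. If $\|A-B\|<\infty$, then $\psi-B$ has finite norm and is orthogonal to $e^{-\theta}H$. Since $\psi-A$ lies in that space, $\|A-B\|^2=\|\psi-A\|^2+\|\psi-B\|^2$. ∎

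**Lemma 2.2.** *The function $u=-2V_x$ is smooth and solves (1.1) for $t>0$. It tends to (1.2) in distributions as $t\to0$. Moreover,*
$$u=\mathcal U(\psi),\qquad \mathcal U(y):=\frac4\pi\int_0^\infty k\rho\operatorname{Im}(y^2)\,dk+\frac4\pi\int_0^1\kappa y^2w\,d\kappa, \tag{2.4}$$
*where the first integral is improper at infinity.*

This $u$ is what we call the solution of (1.1)–(1.2). Formula (2.4) is a trace formula of Deift–Trubowitz type [3].

*Proof.* Replace $r$ on the imaginary axis by $r_n=re^{\kappa^2/n}$, keep $w$, and mark the resulting objects with $n$. The symbols $r_ne^{-2\theta}$ converge in $L^1\cap L^\infty$, and their limit is continuous in $(x,t)$ in that norm. Hence $f_n\to f$ in $H$ and $V_n\to V$, locally uniformly, and $V$ is continuous.

*The regularized solutions.* We use the dressing argument of [19]. The function $f_n$ is smooth in $(x,t)$. By (2.2), the product of any power of $\kappa$ with $f_n$, or with one of its derivatives, is a polynomial plus an element of $H$.

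Let $u_n=-2\partial_xV_n$ and $L=\partial_x^2+u_n$. The formal dressing identities say that $(L-\kappa^2)\psi_n$ and $(\partial_t+p(L^{1/2})_+)\psi_n$ belong to $e^{-\theta}H$. Condition (2.3) is preserved by $\partial_x$, $\partial_t$ and multiplication by $\kappa^2$. Both functions are therefore orthogonal to themselves and vanish, so $u_n$ solves (1.1).

Differentiating the minimum gives $u_n=4R_0$, where $R_j=\Lambda_n(\kappa^{2j+1}\psi_n^2)$. The third order equation for $\psi_n^2$ gives
$$R_j'''+4u_nR_j'+2u_n'R_j=4R_{j+1}',\qquad {}'=\partial_x. \tag{2.5}$$

*Uniform bounds.* We claim that each $R_j$ is bounded on compact subsets of $t>0$, uniformly in $n$. Only the tail $\operatorname{Im}\int_{k_0}^\infty k^{2j+1}r_n\psi_n^2dk$ needs attention. For large $k_0$, one of $e^{\pm2\theta}$ is bounded in a narrow sector with vertex $ik_0$, just to the right of the imaginary axis, and decays exponentially along its right side.

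If this is $e^{-2\theta}$, rotate the contour to that side. The claim follows because $f_n$ is uniformly square integrable there. Otherwise put
$$F_n=e^{\theta}\Big(1+\Lambda_{n,s}\Big(\frac{e^{-\theta(s)}\psi_n(s)}{\kappa-s}\Big)\Big).$$
By (2.2) and the Plemelj formula, $F_n=\bar\psi_n+r_n\psi_n$ on the imaginary axis. Hence
$$\operatorname{Im}(r_n\psi_n^2)=-\operatorname{Im}\frac{r_nF_n^2}{1-r_n^2},$$
and we rotate the contour in this expression instead.

For $j=0$, (2.5) says that $u_n''+3u_n^2-16R_1$ is independent of $x$. It is bounded because its averages against a fixed test function are. This bounds $u_n''$ and $u_n'$. The form $(R_j''+4u_nR_j-4R_{j+1})'=2u_n'R_j$ of (2.5) then bounds each $R_j''$ in the same way, and induction bounds all $x$-derivatives. Thus $u_n\to u$ in $C^\infty_{\rm loc}(t>0)$.

To obtain (2.4), expand $(1+f_n)^2$ in $4R_0$. The term without $f_n$ converges by an integration by parts. The others converge because $\kappa r_n\to\kappa r$ in $L^2\cap L^\infty$.

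*The initial data.* Let $\psi_\pm$ solve $L\psi_\pm=\lambda\psi_\pm$ for the step, with $\psi_+=e^{-\kappa x}$ for $x\ge0$ and $\psi_-=e^{\kappa_1x}$ for $x\le0$. Then $\psi_+e^{\kappa x}-1\in H$, and $F=2\kappa\psi_-/(\kappa+\kappa_1)$ satisfies the hypotheses of Lemma 2.1. We have $B[F]=\psi_+$: it suffices to check this for $x\geq0$, where $F=e^{\kappa x}+re^{-\kappa x}$. Hence $\psi=\psi_+$ at $t=0$.

For $x<0$ we have $\psi_+=\cosh\kappa_1x-(\kappa/\kappa_1)\sinh\kappa_1x$. Expanding as $\kappa\to+\infty$ gives $V(x,0)=\frac12\max(-x,0)$. ∎

## 3. The Minimization Problem

Let $\xi=x/t$ and $\theta_\xi=\theta/t$. Fix $\xi_0>0$ and assume $|\xi|\le\xi_0$. Let $U$ be the least nonnegative superharmonic function in $\operatorname{Re}\kappa>0$ with $U\ge-\theta_\xi$ on $(0,1]$.

The function $C\min\big(\operatorname{Re}\kappa,\operatorname{Re}(\kappa+1)^{-1}\big)$ is a competitor. The obstacle is continuous and a segment is non-thin at each of its points. By the standard theory of reduced functions [1], $U$ is therefore a continuous Green potential,
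$$U(\kappa)=\int\log\Big|\frac{\kappa+s}{\kappa-s}\Big|\,d\nu(s),$$
with $\nu$ carried by the contact set. Thus
$$\varphi=-\operatorname{Re}\theta_\xi-U$$
is subharmonic, $\varphi\le0$ on $(0,1]$, and $\varphi=0$ on $\operatorname{supp}\nu$. These are the Lax–Levermore variational conditions.

In the $\lambda$-plane, set $S=(-\infty,0]\cup\operatorname{supp}\nu$. Let $g$ be the analytic function in $\operatorname{Im}\lambda>0$ with $\operatorname{Re}g=-\varphi$ that is real for $\lambda>1$.

**Lemma 3.1.** *We have*
$$S=(-\infty,b_0]\cup[a_1,b_1]\cup\dots\cup[a_n,b_n],\qquad 0\le b_0<a_1<b_1<\dots<b_n\le1,$$
*with $n\le m+1$, and*
$$\frac{dg}{d\lambda}=\frac{P}{2\sqrt R},\qquad R=(\lambda-b_0)\prod_{j=1}^n(\lambda-a_j)(\lambda-b_j).$$
*Here $P$ is a real polynomial of degree $m+n$ with a zero in each gap $(b_{j-1},a_j)$. Its coefficients and zeros are bounded uniformly in $\xi$.*

*Proof.* Let $I$ be a component of $\{\varphi<0\}\cap(0,1)$, and let $W_I$ be the component of $\{\varphi<0\}$ in $\operatorname{Re}\kappa>0$ containing it. The function $\varphi$ is harmonic in $W_I$ and vanishes on its boundary, so $W_I$ is unbounded.

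Distinct intervals give distinct components. Otherwise a path joining them, folded into the upper half-plane, would form with its mirror image a closed curve in $\{\varphi<0\}$ around a contact point. This contradicts the maximum principle.

By odd reflection, $U$ extends harmonically to $|\kappa|>1$ and vanishes at infinity. On a large half circle, $\varphi$ therefore has the same number of sign changes as $\operatorname{Re}\kappa^{2m+1}$, and is negative on at most $m+1$ arcs. So there are at most $m+1$ intervals $I$.

The contact set is thus a finite union of intervals and points. The points carry no mass, since $U$ is finite. Every contact interval carries mass, since otherwise $\varphi$ would be harmonic near it, zero on it and even in $\operatorname{Im}\lambda$, hence identically zero. This gives the form of $S$.

The derivative $g'$ is real on $\mathbb R\setminus S$ and imaginary on $S$, with at most inverse square root singularities at the edges. Hence $P=2g'\sqrt R$ is a real polynomial. Its degree and leading coefficient are fixed by $g=\theta_\xi+O(1/\kappa)$. It is uniformly bounded on $|\lambda|=4$ because $U$ is uniformly bounded. Rolle's theorem gives the zeros in the gaps. ∎

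We now define the modulated wave. Let $\partial_{\mathbf n}$ be the upward normal derivative on $S$. Put
$$\Sigma=\{\lambda\in S:\partial_{\mathbf n}\varphi>0\},\qquad \tau=|1-r^2|\ \text{ on }\Sigma,\qquad\tau=1\ \text{ on }S\setminus\Sigma .$$
By subharmonicity, $\Sigma$ contains all but finitely many points of $S\cap(0,1)$. Let $\omega_j$ be the harmonic measure of $[a_j,b_j]$ in $\mathbb C\setminus S$, and set
$$\nu_j=\frac1{2\pi}\int_{a_j}^{b_j}\frac{|P|}{\sqrt{|R|}}\,d\lambda,\qquad \Delta_j=-\frac1{2\pi}\int_\Sigma\log|1-r^2|\;\partial_{\mathbf n}\omega_j\,d\lambda .$$
Thus $\nu_j$ is the $\nu$-mass of the $j$-th band.

A divisor consists of points $z_i\in[b_{i-1},a_i]$ and signs $\sigma_i=\pm1$, the sign being immaterial at an endpoint. The real Jacobi inversion theorem states that $\big(\frac12\sum_i\sigma_i\omega_j(z_i)\big)_{j=1}^n$ maps the divisors bijectively onto $(\mathbb R/\mathbb Z)^n$; see [16]. We determine the divisor from
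$$\frac12\sum_{i=1}^n\sigma_i\omega_j(z_i)\equiv t\nu_j+\Delta_j-\frac12\pmod 1,\qquad j=1,\dots,n, \tag{3.1}$$
and define
$$\tilde u(x,t)=b_0+\sum_{j=1}^n(a_j+b_j-2z_j). \tag{3.2}$$
This is the trace formula for a finite-gap potential with spectrum $S$.

Let
$$\Gamma=\kappa\prod_j(\lambda-z_j)\big/\sqrt R .$$
Then $\Gamma>0$ for $\lambda<0$, $\Gamma=-i|\Gamma|$ on $S\cap(0,1)$, and $\Gamma=1+\tilde u/(2\lambda)+O(\lambda^{-2})$. Cauchy's formula gives
$$\tilde u=\frac2\pi\int_{S\cap(0,1)}|\Gamma|\,d\lambda. \tag{3.3}$$
Let $G$ be the Green function of $\mathbb C\setminus S$, and let $h$ be the Poisson integral of $-\frac12\log\tau$ in that domain.

**Lemma 3.2.** *There is an analytic function $M$ in $\mathbb C\setminus S$, real on $\mathbb R\setminus S$, with $Me^\theta=1+O(1/\kappa)$ at infinity and*
$$\log|M|=t\varphi+\tfrac12\log|\Gamma|+h-\tfrac12\sum_j\sigma_jG(\cdot,z_j). \tag{3.4}$$
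*The function $M^*=\Gamma/M$ is also analytic. On $S$,*
$$|M|^2=|\Gamma|/\tau,\qquad M^*=\tau\bar M\quad(\lambda<0),\qquad M^*=-2iw\bar M\quad(0<\lambda<1). \tag{3.5}$$

*Proof.* At an interior point $z_j$, the right side of (3.4) behaves like $\log|\lambda-z_j|$ if $\sigma_j=1$ and is regular if $\sigma_j=-1$. By Green's identity, its flux around the $j$-th band, divided by $2\pi$, is
$$t\nu_j-\tfrac12+\Delta_j-\tfrac12\sum_i\sigma_i\omega_j(z_i).$$
If some $z_i$ is an edge, this remains true modulo $1$. The flux is an integer by (3.1), so $M$ is single valued. We normalize it to be positive for large $\lambda>0$.

For large negative $\lambda$, $\tau$ is identically $1$ or identically $1-r^2$. Reflection across the imaginary $\kappa$-axis then shows that $\log(Me^\theta)$ is analytic and zero at $\kappa=\infty$. Formulas (3.5) follow from (3.4) and the arguments of $\Gamma$. ∎

## 4. Asymptotic Solutions

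Let $\ell(\xi)=\min_j(b_j-a_j)$, with $\ell=1$ if $n=0$.

**Theorem 4.1.** *There is $\delta>0$, depending only on $m$, with the following property. For every real odd polynomial $p$ of degree $2m+1$ and every $\xi_0>0$, there is $C$ such that the solution of (1.1)–(1.2) with $\epsilon=1$ satisfies*
$$|u(x,t)-\tilde u(x,t)|\le Ct^{-\delta}$$
*whenever $t\ge1$, $|x|\le\xi_0t$ and $\ell(x/t)\ge t^{-\delta}$. In particular, the estimate holds on every fixed ray for large $t$.*

No lower bound on the gaps or on the density of $\nu$ is required. We prove the theorem through five lemmas, which lead to two trial functions for Lemma 2.1.

We may assume that $t$ is large. The letter $K$ denotes exponents depending only on $m$. Put $\eta=t^{-a}$ and assume $\ell\ge\eta^{1/4}$. We will first choose $a>0$ small and then an integer $N$ large, both depending only on $m$. The exponents $K$ are independent of $a$ and $N$, but the constants $C$ need not be.

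Let $\mathcal E\subset S$ consist of $0$, the edges of $S$, and, for each complex zero of $P$, a nearest point of $S$. Put
$$d(\lambda)=\min(1,\operatorname{dist}(\lambda,\mathcal E)),\qquad M_0=Me^{tg},\qquad M_0^*=M^*e^{-tg}.$$

**Lemma 4.2.** *On $S$ we have*
$$|\Gamma|\,|d\kappa|\le C\ell^{-K}d^{-1/2}(1+|\lambda|)^{-1/2}d\lambda,\qquad \nu(I)\le C\ell^{-K}|I|^{1/2} \tag{4.1}$$
*for every interval $I$ in the variable $\kappa$. In $\operatorname{Im}\lambda\ge0$,*
$$|M_0|^2+|M_0^*|^2\le C(1+|\lambda|)^{n+3/2}\,|\lambda(\lambda-1)R|^{-1/2}. \tag{4.2}$$
*On $S\setminus\mathcal E$, the function $\gamma=\bar M_0/M_0$ and the phase $g$ satisfy, for $j\geq1$,*
$$|\gamma^{(j)}|\le C_jd^{-2j},\qquad |g'|\ge cd^K,\qquad|g^{(j)}|\le C_jd^{-K-j}(1+|\lambda|)^m. \tag{4.3}$$
*For large $|\lambda|$, also $|\gamma'|\le C/|\lambda|$.*

*Proof.* We have $|\Gamma||d\kappa|=\prod|\lambda-z_j|\,d\lambda/(2\sqrt{|R|})$. For bounded $\lambda\in S$, each gap, including $(b_n,\infty)$, contributes a factor at most $C\operatorname{dist}(\lambda,\text{gap})^{-1/2}$. The nearest gap is at distance at least $d$, and the others at distance at least $\ell/2$. Large $\lambda$ is immediate. The density of $\nu$ obeys the same bound because $P$ vanishes in each gap. This proves (4.1).

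Comparison with the Green function of $\operatorname{Re}\kappa>0$ gives
$$|\lambda-z_j|e^{G(\lambda,z_j)}\le|\kappa+\sqrt{z_j}|^2 .$$
Since $\tau\le2$, we have $e^{-2h}\le2$. The function $\log|(\kappa+1)^{3/2}\kappa^{-1}(\kappa-1)^{-1/2}|$ is superharmonic, is bounded below, and majorizes $-\log\tau-C$ on $S$. Hence
$$e^{2h}\le C(1+|\lambda|)|\lambda(\lambda-1)|^{-1/2}.$$
Now (4.2) follows from (3.4).

Consider the upper half disc of radius $d(\lambda_0)/2$ about $\lambda_0\in S\setminus\mathcal E$. There $M_0M_0^*=\Gamma$ and $|\Gamma|\ge cd^K$, so (4.2) gives $\big|\log|M_0|\big|\le C\log(2/d)$. On the diameter, $\log|M_0|=\frac12\log(|\Gamma|/\tau)$, and this explicit function extends analytically to the disc with the same bound. Reflection and Cauchy's estimates give the bounds for $\gamma^{(j)}$. For large $|\lambda_0|$ we use the radius $|\lambda_0|/2$, on which all these logarithms are bounded.

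Finally, each zero of $P$ is at distance at least $d(\lambda)/2$ from $\lambda\in S$. The bounds for $g$ follow from Lemma 3.1. ∎

We next construct an analytic factor which suppresses the trial functions near $\mathcal E$. For $e\in\mathcal E$ put
$$Z_e=\frac{\sqrt{(\lambda-a_j)(\lambda-b_j)}}{\lambda-e}\quad\text{if }e\in[a_j,b_j],\qquad Z_e=\frac{\sqrt{\lambda-b_0}}{\lambda-e}\quad\text{if }e\le b_0 .$$
Each $Z_e$ is imaginary on its own band and positive on the rest of the real line, and $\operatorname{Re}Z_e\ge0$ everywhere. Define
$$D=\prod_{e\in\mathcal E}\left(\frac{1+\eta^{1/8}Z_e(\infty)}{1+\eta^{1/8}Z_e}\right)^N .$$

**Lemma 4.3.** *The function $D$ is analytic off $S$, real on $\mathbb R\setminus S$, bounded by $C$, and equal to $1+O(1/\kappa)$ at infinity. Moreover,*
$$|D|\le Cd^{N/4}\quad\text{where }d\le2\eta,\qquad \int_S|D-1|^2|\Gamma||d\kappa|\le C\ell^{-K}\eta^{1/16}. \tag{4.4}$$
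*On $S$, the $j$-th derivative of $\bar D/D$ is bounded by $C_jd^{-Kj}$.*

*Proof.* We have $|1+\eta^{1/8}Z_e|\ge\max(1,\eta^{1/8}|Z_e|)$. This gives the boundedness and the derivative estimates.

Suppose $d(\lambda)\le2\eta$, and let $e$ be the point of $\mathcal E$ nearest to $\lambda$. Every edge is at distance at least $d$ from $\lambda$, and one end of any bounded band is at distance at least $\ell/2$. Hence
$$\eta^{1/8}|Z_e|\ge c\,\eta^{1/8}(\ell/d)^{1/2}\ge c\,d^{-1/4},$$
which proves the first inequality in (4.4). The second follows from (4.1) and
$$|D-1|\le C\min\big(1,\ \eta^{1/8}d^{-1}(1+|\lambda|)^{-1/2}\big).\qquad∎$$

Choose a smooth $\chi:S\to[0,1]$ with $|\chi^{(j)}|\le C_j\eta^{-j}$ such that

- $\chi=0$ where $d\le\eta$ or $|\lambda|\ge2/\eta$;
- $\chi=1$ where $d\ge2\eta$ and $|\lambda|\le1/\eta$.

Put $b=|r|\mathbf 1_\Sigma$ and $b^*=r\mathbf 1_{S\setminus\Sigma}$. Define
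$$v=\chi\,b\,\frac{\overline{MD}}{MD},\qquad v^*=\chi\,b^*\frac{\overline{M^*D}}{M^*D}$$
on $S$, and extend them by zero. Let
$$X(\lambda)=\frac1\pi\int\frac{\operatorname{Im}v(s)}{s-\lambda}\,ds,$$
and define $X^*$ from $v^*$ in the same way.

**Lemma 4.4.** *If $a$ is small, then for every $j$,*
$$|X-v|+|X^*-v^*|\le C_jt^{-j}(1+|\lambda|)^{-1}\quad\text{on }\mathbb R .$$

*Proof.* We have $X=v-2\operatorname{Re}\Pi_-v$, where $\Pi_-$ is the projection onto negative frequencies. On $S$,
$$\bar M/M=\gamma\, e^{2it\operatorname{Im}g},\qquad(\operatorname{Im}g)'=\partial_{\mathbf n}\varphi .$$
By (4.3), the phase of $v$ therefore increases at a rate at least $ct\eta^K$ on its support. The same holds for $v^*$, because both the phase and the sign of $\partial_{\mathbf n}\varphi$ are reversed.

Consider the Fourier transforms of $v(s)$ and $sv(s)$ at a frequency $\omega\le0$. By Lemmas 4.2 and 4.3, each integration by parts gains a factor $C\eta^{-K}/(t+|\omega|)$. If $aK<1/2$, both transforms are $O((t+|\omega|)^{-j})$ for every $j$. This bounds $\Pi_-v$ and $\lambda\Pi_-v$. The proof for $v^*$ is identical. ∎

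Our trial functions are
$$\hat A=MD(1+X),\qquad F=M^*D(1+X^*). \tag{4.5}$$
For large $N$, (4.2) and (4.4) show that $\hat Ae^\theta$ and $Fe^{-\theta}$ are bounded in $\operatorname{Im}\lambda>0$, for fixed $t$. Both trial functions are real on $\mathbb R\setminus S$, and $\hat Ae^\theta=1+O(1/\kappa)$. So $F$ is admissible in Lemma 2.1. The function $\hat A$ needs a correction, because it is not exactly real on the bands.

**Lemma 4.5.** *There is $A\in e^{-\theta}(1+H)$ with*
$$\|A-\hat A\|\le Ct^K\Big(\int_0^1(\operatorname{Im}\hat A)^2d\kappa\Big)^{1/2},$$
*where, on the left, $\hat A$ is replaced by its real part on $(0,1)$.*

*Proof.* We work in the variable $\kappa$. For $i=1,2$, choose one node $s_{il}$ for each positive integer value $l$ attained by $t\nu((0,s])+c_i$, where $c_1=\frac14$ and $c_2=\frac34$. Put
$$Q_i=e^{-\theta}\prod_l\frac{\kappa-s_{il}}{\kappa+s_{il}} .$$
Then $|Q_i|=1$ on the imaginary axis.

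Let $\varsigma=t^{-K}$ with $K$ large. By (4.1) and $\ell\geq1/t$, nodes from different families are more than $4\varsigma$ apart. For $\kappa\in(0,1)$, split the kernel $\log|(\kappa+s)/(\kappa-s)|$ into its minimum with $\log(1/\varsigma)$ and a nonnegative remainder.

As a function of $s$, the truncated kernel has total variation at most $2\log(1/\varsigma)$. The counting function of the nodes differs from $t\nu((0,s])$ by at most $1$. So the truncated kernel contributes at most $3\log(1/\varsigma)$ to $\big|\log|Q_i|-t\varphi\big|$.

The remainder is supported in $|s-\kappa|\le2\varsigma$. By (4.1), its integral against $t\nu$ is bounded. Its sum over the nodes is nonnegative, and vanishes for at least one of the two families. Since $\varphi\le0$ on $(0,1)$, with equality on $S$, we obtain
$$|Q_i|\le C\varsigma^{-3}\ \text{ on }(0,1),\qquad\max_i|Q_i|\ge c\,\varsigma^3\ \text{ on }S\cap(0,1).$$

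Write $\operatorname{Im}\hat A=y_1+y_2$ on $(0,1)$, with disjoint supports and $|Q_i|\ge c\varsigma^3$ where $y_i\neq0$. Set
$$A=\hat A-\sum_{i=1}^2\frac{Q_i(\kappa)}\pi\int_0^1\frac{y_i(s)\,ds}{Q_i(s)(s-\kappa)} .$$
Then $Ae^\theta-1$ lies in the Hardy class of the first quadrant and is real on $(0,\infty)$. By reflection it belongs to $H$. The Cauchy integral is bounded from $L^2(0,1)$ to $L^2$ of either axis, which gives the estimate. ∎

Write $Ty=y+b\bar y$ on $S$, extended by zero to the gaps, and put $\psi^0=TM$.

**Lemma 4.6.** *For suitable $a$ and $N$, we have $\|\psi-\psi^0\|\le C\ell^{-K}\eta^{1/32}$.*

*Proof.* From (2.1) and (3.5), every complex function $\zeta$ on $S$ satisfies
$$\|T(M\zeta)\|^2\le C\int_S|\zeta|^2|\Gamma||d\kappa|. \tag{4.6}$$
Indeed, on $\Sigma\cap(-\infty,0)$ the integrand in (2.1) is at most $2(1-\rho^2)|M\zeta|^2$. On $S\setminus\Sigma$ it is at most $2|M\zeta|^2$, and on $S\cap(0,1)$ it is at most $4w|M\zeta|^2$. Each of these equals $2|\Gamma||\zeta|^2$. By (4.4) and (4.6), both $T(MD)$ and $T(M\bar D)$ lie within $C\ell^{-K}\eta^{1/32}$ of $\psi^0$.

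By (4.2), (4.4) and Lemma 4.4, on $S$ we have
$$\hat A=T(MD)+\mathcal R,\qquad F=M^*D+b^*\overline{M^*D}+\mathcal R^*,$$
where
$$|\mathcal R|+|\mathcal R^*|\le\begin{cases}Cd^{N/4-K},&d\le2\eta,\\ C/|\lambda|,&|\lambda|\ge1/\eta,\\ C_jt^{-j},&\text{elsewhere, for every }j.\end{cases} \tag{4.7}$$

*The dual function.* Formulas (3.5) give the exact identity
$$B\big[M^*D+b^*\overline{M^*D}\big]=T(M\bar D)\quad\text{on }S .$$
In the gaps $B[F]=0$, since $F$ is real there. On $S$ we have $1-\rho\ge cd$ for $\lambda<0$ and $w\ge cd$ for $\lambda>0$. Hence, for large $N$,
$$\|B[F]-T(M\bar D)\|^2\le C\int_S|\mathcal R^*|^2\frac{|d\kappa|}d\le C\eta^{3/2}.$$

*The primal function.* On $S$, the remainder $\mathcal R$ likewise contributes at most $C\eta^{3/2}$ to the squared norm. On $(0,1)\setminus S$, (4.2) gives $w|M_0|^2\le C|R|^{-1/2}$. Together with (4.4) and Lemma 4.4, this yields
$$\int_{(0,1)\setminus S}\hat A^2w\,d\kappa\le C\eta^{-K}\int_{(0,1)\setminus S}e^{2t\varphi}d\lambda .$$
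Remove intervals of radius $\varrho$ about the real parts of the zeros of $P$. On the remaining intervals, whose number is bounded, $\varphi\le0$ and $|\varphi'|\ge c\varrho^{2m+1}$. The last integral is therefore at most $C\varrho+C/(t\varrho^{2m+1})$. We take $\varrho=t^{-1/(2m+2)}$, and fix $a$ so small that Lemma 4.4 applies and $\eta^{-K}t^{-1/(2m+2)}\le\eta^{3/2}$.

Since $T(MD)$ is real on $(0,1)$, (4.7) bounds the $L^2$ norm of $\operatorname{Im}\hat A$ there by $C(\eta^{N/4-K}+t^{-j})$. We now fix $N$ so large that Lemma 4.5 gives $\|A-\hat A\|\le C\eta$.

Thus $A$ and $B[F]$ both lie within $C\ell^{-K}\eta^{1/32}$ of $\psi^0$, and Lemma 2.1 completes the proof. ∎

*Proof of Theorem 4.1.* Put $y=\psi-\psi^0$. Since $k\rho\le C(1-\rho)^{1/2}$, we have $|\mathcal U(y)|\le C\|y\|^2$. For $\lambda<0$,
$$|\psi^0|^2\le\frac{4\Gamma}{1-\rho},\qquad\frac{(k\rho)^2}{(1-\rho)^2}\le\frac C{1+k^2}.$$
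By the Cauchy–Schwarz inequality and (4.1), the cross term in $\mathcal U(\psi^0+y)$ is at most
$$C\|y\|\Big(\int_0^\infty\frac{\Gamma\,dk}{1+k^2}+\int_{S\cap(0,1)}|\Gamma|\,d\kappa\Big)^{1/2}\le C\ell^{-K}\|y\| .$$
Hence (2.4) and Lemma 4.6 give $|u-\mathcal U(\psi^0)|\le C\ell^{-K}\eta^{1/32}$.

It remains to evaluate $\mathcal U(\psi^0)$. For $\lambda<0$ we have $\operatorname{Im}(\psi^0)^2=(1-b^2)\operatorname{Im}M^2$. On $S\cap(0,1)$ we have $(\psi^0)^2=2|M|^2+2\operatorname{Re}M^2$. By (3.3) and (3.5),
$$\mathcal U(\psi^0)-\tilde u=\frac4\pi\int_0^\infty k\rho\,\Gamma\operatorname{Im}\frac M{\bar M}\,dk+\frac2\pi\int_{S\cap(0,1)}|\Gamma|\operatorname{Re}\frac M{\bar M}\,d\lambda .$$

By (4.1), the set $d\le\eta$ contributes at most $C\ell^{-K}\eta^{1/2}$. On the rest of any bounded range of $\lambda$, one integration by parts and (4.3) give $C\eta^{-K}/t$. For large $k$, the amplitude $k\rho\Gamma\bar\gamma$ is $O(1/k)$ with derivative $O(1/k^2)$, while the phase has derivative comparable to $tk^{2m}$. The tail is therefore $O(1/t)$.

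Altogether $|u-\tilde u|\le C\ell^{-K}t^{-a/32}$. The theorem follows with $\delta=a/(32(K+1))$, for which $\ell\ge t^{-\delta}$ implies $\ell\ge\eta^{1/4}$. ∎

## 5. Self-similar Solutions

We now take $p=4^m\kappa^{2m+1}$ with $m\ge2$, and restore $\epsilon$. Let $R=\prod_{i=1}^3(\lambda-u_i)$, where $u_1>u_2>u_3$. Let $P_j$ be the polynomial determined by
$$P_j/\sqrt R=\lambda^{j-1/2}+O(\lambda^{-3/2}),\qquad\int_{u_3}^{u_2}P_j\,d\lambda/\sqrt R=0 .$$
The Whitham speeds are $\mu_i=c_mP_m(u_i)/P_0(u_i)$, with $c_m=4^m(2m+1)$.

Theorem 3.1 of [14] gives constants $\alpha<\beta<4^m$ and a continuous self-similar solution with $u_1=1$, determined by
$$\xi=\mu_2=\mu_3\quad(\alpha<\xi\le\beta),\qquad \xi=\mu_2,\ \ u_3=0\quad(\beta\le\xi<4^m).$$
The function $u_2$ increases with $\xi$ and reaches $1$ at $\xi=4^m$. Theorem 4.1 of [14] constructs a nonnegative solution of the variational conditions. In the variable $\lambda$, its support is $[0,1]$ for $\xi\le\alpha$, is $[0,u_3]\cup[u_2,1]$ for $\alpha<\xi<4^m$, and is empty for $\xi\ge4^m$.

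As in [14], let $q(u_1,u_2,u_3)$ be the symmetric polynomial solving
$$2(u_i-u_j)\,\partial_i\partial_jq=\partial_iq-\partial_jq,\qquad q(u,u,u)=\frac{2^m(2m+1)!!}{m!}u^m .$$
Let $s=(u_2-u_3)/(u_1-u_3)$, and let $\mathsf K,\mathsf E$ be the complete elliptic integrals with parameter $s$.

**Theorem 5.1.** *There is $\delta>0$ such that*
$$u(x,t;\epsilon)=\tilde u+O\big((\epsilon/t)^\delta\big),$$
*uniformly for $\epsilon\le t$ and $|x|\le\xi_0t$, outside the sector $4^m-(\epsilon/t)^\delta<x/t<4^m$. Here $\tilde u=1$ for $x\le\alpha t$ and $\tilde u=0$ for $x\ge4^mt$. In between,*
$$\tilde u=u_2+u_3-1+2(1-u_3)\operatorname{dn}^2\!\Big(\sqrt{1-u_3}\,\Big(\frac{x-qt}\epsilon-x_0\Big)+\mathsf K\,;\,s\Big), \tag{5.1}$$
*where $q=q(1,u_2,u_3)$,*
$$x_0=\frac1{2\pi}\Big(\int_{u_2}^1-\int_{\Sigma_0}\Big)\frac{\log|1-r^2|}{\sqrt{|R|}}\,d\lambda,\qquad \Sigma_0=\Big\{\lambda<u_3:\ \frac{c_mP_m(\lambda)}{P_0(\lambda)}>\frac xt\Big\}.$$

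*Proof.* By scaling, $u(x,t;\epsilon)=u(x/\epsilon,t/\epsilon;1)$.

The Green potential of the minimizer in [14], divided by $t$, majorizes $-\theta_\xi$ on $(0,1]$ and equals it on the support. By the domination principle it equals $U$. Thus $S=(-\infty,1]$ for $\xi\le\alpha$ and $S=(-\infty,0]$ for $\xi\ge4^m$, which gives the two constant states.

Between them, $S=(-\infty,u_3]\cup[u_2,1]$. The expansion of $g$ at infinity and the vanishing of $\varphi$ at both ends of the gap give $P=\xi P_0-c_mP_m$. Hence $\Sigma\cap(-\infty,u_3)=\Sigma_0$, and
$$\nu_1=\Omega-\xi\mathsf k,\qquad\Omega=\frac{c_m}{2\pi}\int_{u_2}^{u_1}\frac{P_m\,d\lambda}{\sqrt{|R|}},\qquad\mathsf k=\frac1{2\pi}\int_{u_2}^{u_1}\frac{P_0\,d\lambda}{\sqrt{|R|}}=\frac{\sqrt{u_1-u_3}}{2\mathsf K}.$$
The last equality is Legendre's relation.

Lemmas 2.1 and 2.2 of [14] give
$$\partial_i\Omega=\mu_i\,\partial_i\mathsf k,\qquad\mu_i=q+\frac{\mathsf k}{\partial_i\mathsf k}\,\partial_iq. \tag{5.2}$$
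So $\Omega-q\mathsf k$ is constant. It is homogeneous of positive degree, and hence zero.

On the gap, $\omega_1'=\mathsf k/\sqrt{|R|}$, so
$$z_1=u_3+(u_2-u_3)\operatorname{sn}^2\big(\mathsf K\,\omega_1(z_1)\big).$$
Also $\partial_{\mathbf n}\omega_1$ equals $\mathsf k/\sqrt{|R|}$ on $(-\infty,u_3)$ and $-\mathsf k/\sqrt{|R|}$ on $(u_2,1)$, so $\Delta_1=\mathsf kx_0$. Substitution into (3.1) and (3.2) gives (5.1).

Finally, $\ell=1$ outside $(\alpha,4^m)$ and $\ell=1-u_2$ inside. This is bounded below except near $\xi=4^m$. There $u_3=0$, and (5.2), with $q(1,1,0)=4^m$, gives
$$4^m-\xi=O\big((1-u_2)\mathsf K\big)=O(\ell^{1/2}).$$
Theorem 4.1 therefore applies outside the stated sector, after $\delta$ is decreased. ∎

The weak limit follows from (5.1). By (5.2) and the equations for $u_2$ and $u_3$, we have $d\nu_1/d\xi=-\mathsf k\ne0$, so the fast phase is nowhere stationary. For fixed $t>0$, the Riemann–Lebesgue lemma then shows that $u(\cdot,t;\epsilon)$ converges weakly on compact subsets of $x\ne4^mt$. In the Whitham zone the limit is the mean of (5.1),
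$$u_2+u_3-1+2(1-u_3)\,\mathsf E/\mathsf K .$$
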